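\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{known}{Theorem}
\newtheorem*{question}{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Pseudoconvex boundaries in projective spaces]{Pseudoconvex boundaries in projective spaces: topology and strictly psh functions}
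\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $n$ large, we show that every smoothly bounded pseudoconvex domain in $\P^n$ is isotopic to a pseudoconvex domain $U$ with real-analytic boundary such that no strictly psh function exists near $\partial U$. This answers a question of Sibony in the negative. It also shows that Kohn's regularity theorem for the $\dbar$-equation fails in $\P^n$.

In all dimensions, and with no topological hypothesis, we prove that a smooth pseudoconvex boundary in $\P^n$ carries no positive $\ddbar$-closed current of bidimension $(p,p)$, $p\geq 2$.
\end{abstract}

\maketitle

\noindent{\bf Classification AMS 2020:} Primary 32T27, 32U10; Secondary 32U40, 32W05, 37F75.

\section{Introduction}

Let $U\subsetneq\P^n$ be a pseudoconvex domain with smooth boundary. We study the existence of a strictly plurisubharmonic (psh) function in a neighborhood of $\partial U$. In $\C^n$ such a function always exists, and it is the weight used by Kohn \cite{K} to solve $\dbar$ smoothly up to the boundary. In $\P^n$ the domain $U$ is Stein \cite{T} and has a bounded psh exhaustion function \cite{OS}, which gives Sobolev estimates of small order for $\dbar$ \cite{CSW}. The main result of \cite{S} is the following.

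\begin{known}[Sibony]
Let $U\subset\P^n$, $n\geq3$, be a strongly $(n-2)$-complete domain with $\Cc^1$ boundary, for instance a pseudoconvex one. If $H^{2n-2}_{\rm dR}(U)\neq0$, then a strictly psh function exists near $\partial U$.
\end{known}

The topological hypothesis has to be replaced, because it is never satisfied. Indeed, $U$ has a Morse exhaustion function whose Levi form has three positive eigenvalues. Its critical points have index at most $2n-3$, so $H^{2n-2}_{\rm dR}(U)=0$, by the classical argument of Andreotti and Frankel.

In \cite[Section 6]{S}, Sibony asks whether the conclusion holds for smooth pseudoconvex domains with $H^2_{\rm dR}(U)=0$. More generally, one can ask which topological hypotheses give the conclusion. Our main result settles this in high dimension: only those which no pseudoconvex domain satisfies.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Let $D\subsetneq\P^n$, $n\geq n_0$, be a pseudoconvex domain with smooth boundary. Then a smooth isotopy of $\P^n$ takes $D$ to a domain $U$ such that:
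\begin{enumerate}
\item $U$ is pseudoconvex and $\partial U$ is real-analytic;
\item the weakly pseudoconvex points of $\partial U$ form a compact manifold $M$ of real dimension $10$, foliated by Riemann surfaces;
\item there is no strictly psh function in a neighborhood of $\partial U$.
\end{enumerate}
\end{theorem}

In $\C^n$, a compact real-analytic hypersurface contains no complex disc \cite{DF2}. In $\P^2$, a connected real-analytic boundary with a strictly pseudoconvex point has a strictly psh function in a neighborhood \cite[Theorem 6.4]{S}. Neither result extends to $\P^n$ for large $n$. Taking for $D$ a ball, we get the following.

\begin{corollary}\label{cor}
For $n\geq n_0$ there is a pseudoconvex domain $U\subset\P^n$ with real-analytic boundary, with $\overline U$ diffeomorphic to a closed ball, and with no strictly psh function near $\partial U$. Moreover, there is a smooth $\dbar$-closed $(0,1)$-form $\beta$ near $\overline U$ such that $\dbar u=\beta$ has no bounded solution in $U$. In particular there is no solution in $\Cc^\infty(\overline U)$, or in the Sobolev space $W^s(U)$ with $s>n$.
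\end{corollary}

So the answer to Sibony's question is negative. The extension of Kohn's theorem to $\P^n$, which is Problem 1 in the recent survey of Shaw \cite{Sh}, is false as well.

By \cite[Proposition 3.1]{S}, the conclusion of Sibony's theorem means that $\partial U$ carries no non-zero positive $\ddbar$-closed current of bidimension $(1,1)$. We show that in every higher bidimension it holds with no topological hypothesis.

\begin{theorem}\label{pos}
Let $U\subsetneq\P^n$, $n\geq2$, be a pseudoconvex domain with smooth boundary.
\begin{enumerate}
\item Let $T$ be a positive $\ddbar$-closed current of bidimension $(p,p)$, $p\geq1$, supported on $\partial U$. If $p\geq2$, or if $T$ is closed, then $T=0$.
\item If each component of the set of weakly pseudoconvex points has finite $2$-dimensional Hausdorff measure, there is a strictly psh function near $\partial U$.
\end{enumerate}
\end{theorem}

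The case of measure zero in (2) is \cite[Corollary 3.5]{S}. The integer $n_0$ in Theorem \ref{main} is large and we do not estimate it. Sibony's question remains open in low dimensions.

In other projective manifolds, Levi-flat boundaries give domains with property (3), for example the disc bundles of Diederich and Ohsawa \cite{DO}. In $\P^n$, $n\geq3$, such boundaries are excluded by Siu's theorem \cite{Siu}. Our domains are closer to the worm domain of Diederich and Forn\ae ss \cite{DF1}, see also Bedford and Forn\ae ss \cite{BF}. The annulus of the worm is replaced by a flat bundle $M$ over a compact curve, with fiber $S^1\times S^7$. Near $M$ the domain is modeled on
\[
2\Re w>h|w|^2+\frac{|\Im\zeta_0|^2}{b_0}+\frac{|\Im\zeta_1|^2}{b_1}+\|v\|^2 .
\]
Along the leaves of $M$, we need $h$ subharmonic, $b_0$ and $b_1$ superharmonic, and $\|\cdot\|$ negatively curved. We construct $h,b_0,b_1$ in Section 2, the embedding and the metric in Section 3, and the domain in Section 4. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{pos} is proved in the last section.

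\section{Flat sphere bundles over a curve}

A \emph{curve} is a compact connected Riemann surface. A \emph{cover} is a non-constant holomorphic map between curves. We use the same letter for an object and for its pull-back.

Let $V_0$, $V_1$ be flat real vector bundles over a curve $C$, with fibers $\R^{1,2}$, $\R^{1,8}$ and holonomy in $SO^+(1,2)$, $SO^+(1,8)$. Let $\Vc_i$ be the holomorphic bundle $V_i\otimes\C$. The isotropic lines of $V_0$ and of $V_1$ form bundles with fibers $S^1$ and $S^7$. Let $M$ be their fiber product. It is foliated by the graphs of local flat sections, and the leaves are \'etale over $C$.

A \emph{density of weight} $(j,k)$ is a smooth real function $f(z,\xi_0,\xi_1)$, where $z\in C$ and $\xi_i\in V_{i,z}$ is a future isotropic vector, which is homogeneous of degree $-j$ in $\xi_0$ and $-k$ in $\xi_1$. When $\xi_0,\xi_1$ are local flat sections, $f$ becomes a function of $z$. Its differential is denoted by $\nabla f$, and the $2$-form $d*df$ by $\Delta f$. If $f>0$, then $\Delta f/f$ is a $2$-form along the leaves of $M$.

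\begin{proposition}\label{dens}
One can choose $C$, $V_0$, $V_1$ so that:
\begin{itemize}
\item[(a)] $\Vc_0$ has an isotropic holomorphic line subbundle $A$ of positive degree, which is nowhere real;
\item[(b)] $\Vc_1$ is semistable;
\item[(c)] there are positive densities $h,b_0,b_1$, of weights $(36,6)$, $(34,6)$, $(36,4)$, with $\Delta h>0$, $\Delta b_0<0$ and $\Delta b_1<0$.
\end{itemize}
These properties then hold on every cover of $C$.
\end{proposition}

\begin{proof}
Observe first that in (c) it is enough to have strict inequalities outside the fibers over finitely many points. Let $\chi$ be a smooth function on $C$, equal to $|z|^2$ in a coordinate centered at each of these points. Then
\[
\Delta\big((1+\delta\chi)h\big)=(1+\delta\chi)\Delta h+\delta\,(h\Delta\chi+2d\chi\wedge*\nabla h).
\]
The last bracket is positive near the exceptional fibers. So the sum is positive everywhere for small $\delta>0$. For $b_i$ we use the factor $1-\delta\chi$. Since semistability is preserved by finite pull-back, this also proves the last assertion.

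\smallskip
\noindent\emph{Step 1. The base.} On a curve $C_1$ of genus $8$, choose closed real $1$-forms $\gamma_1,\dots,\gamma_8$ with disjoint supports and independent cohomology classes. Let $\beta_1,\dots,\beta_8$ be $L^2$-orthonormal harmonic forms which span the same classes. Let $\phi$ be a non-constant meromorphic function on $C_1$. For $R>0$, let $C_0\to C_1$ be the cover of degree $e\leq2$ on which $\sqrt{\phi^4-R^4}$ is single-valued. The form $\alpha=d\phi/\sqrt{\phi^4-R^4}$ comes from an elliptic curve and is holomorphic on $C_0$. Let $\mu$ be the multiple of $i\alpha\wedge\overline\alpha$ of mass one.

We pull back the $\gamma_i$ and $\beta_i$ to $C_0$, and divide the $\beta_i$ by $\sqrt e$ so that they remain orthonormal. Put $\mu'=\sum\beta_i\wedge*\beta_i$. When $R\to0$, the image of $\mu$ on $C_1$ concentrates at the zeros of $\phi$, while the image of $\mu'$ is a fixed smooth form. By the Cauchy--Schwarz inequality we can fix $R$ so that
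\begin{equation}\label{small}
\int_{C_0}\sqrt{\mu\mu'}<\frac1{200}.
\end{equation}
Let $q$ be a large integer, and put $t=2\pi/q$ and $\epsilon=\sqrt{200\,t}$. The error terms below refer to $q\to\infty$. They are uniform with respect to a fixed metric on $C_0$.

\smallskip
\noindent\emph{Step 2. The bundle $V_0$.} Let $p$ be a zero of $\alpha$, and let $G$ solve $\Delta G=2\pi(\delta_p-\mu)$ on $C_0$. Since $\mu$ vanishes at $p$, the forms $e^{-2G/q}\mu$ are continuous and converge uniformly to $\mu$. For $u$ continuous, let $\mu_u$ be the multiple of $e^{2u-2G/q}\mu$ of mass one. For $q$ large, the map $u\mapsto t\Delta^{-1}(\mu_u-\mu)$ is a contraction of the unit ball of $\Cc^0(C_0)$. Its fixed point satisfies $u=O(t)$. Define
\begin{equation}\label{sigma}
\sigma=t\mu_u=\frac{\epsilon^2}{200}\,(\mu+o(1)).
\end{equation}
Outside the zeros of $\alpha$ we have $\Delta(u-G/q)=\sigma$. So $\sigma$ is there the area form of a smooth conformal metric of curvature $-1$. At a zero of $\alpha$ of order $m$, the cone angle is $2\pi(m+1)$, except at $p$, where it is $2\pi(m+1-1/q)$.

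Take a cover $C\to C_0$ whose ramification indices above $p$ are multiples of $q$. On $C$ all the angles are multiples of $2\pi$. Hence the developing map extends holomorphically across the cone points \cite{He}. It maps the universal cover of $C$ to the upper half-plane, and it is equivariant for a representation in $PSL_2(\R)=SO^+(1,2)$. This representation defines $V_0$.

Identify $\P^1$ with the conic of isotropic lines in $\R^{1,2}\otimes\C$. The tautological bundle is then the canonical bundle of $\P^1$. The developing map gives a nowhere real isotropic line subbundle $A\subset\Vc_0$, of degree $\frac1{2\pi}\int_C\sigma>0$. This is (a). The Poisson kernel, composed with the developing map, is a positive density $P_0$ of weight $(1,0)$ with
\begin{equation}\label{P0}
\Delta P_0=0,\qquad \nabla\log P_0\wedge*\nabla\log P_0=\sigma .
\end{equation}

\smallskip
\noindent\emph{Step 3. The bundle $V_1$.} Let $X_1,\dots,X_8$ be the standard boosts in $\mathfrak{so}(1,8)$. We can write $\sum\beta_iX_i=\sum\gamma_iY_i+dF$, with constants $Y_i$ and a function $F$ on $C_0$, all with values in $\mathfrak{so}(1,8)$. The connection $d+\epsilon\sum\gamma_iY_i$ on $C_0\times\R^{1,8}$ is flat, because the $\gamma_i$ have disjoint supports. It defines $V_1$. After the gauge transformation $\exp(\epsilon F)$ it becomes $d+\theta$, with
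\[
\theta=\epsilon\sum\beta_iX_i+\epsilon^2\theta_2+O(\epsilon^3).
\]
For a constant Hermitian metric, the Chern curvature of $\Vc_1$ is $O(\epsilon)$. So on $C_0$ the degree of any holomorphic subbundle is at most $O(\epsilon)$, hence at most $0$. As $\deg\Vc_1=0$, we get (b).

The Lie algebra acts on functions on the future cone. Let $P_1(\xi_1)$ be the inverse of the time coordinate of $\xi_1$. At $\xi_1=(1,x)$, $x\in S^7$, the boost $\exp(sX_i)$ transforms $P_1^k$ into $(\cosh s-x_i\sinh s)^{-k}$. Therefore
\begin{equation}\label{casimir}
X_iP_1^k=kx_iP_1^k,\qquad \sum X_i^2P_1^k=k(k-7)P_1^k .
\end{equation}
In our trivialization $\nabla f=df+\theta f$, where $d$ acts on the variable $z$. Thus
\[
\Delta f=d*df+2\theta\wedge*df+(d*\theta)f+(\theta\wedge*\theta)f .
\]
We now add a corrector, as in homogenization theory. For each $\xi_1$, the right hand side of
\[
d*dg_k=k(k-7)P_1^k\,\mu-(d*\theta_2)P_1^k-\sum_{i,j}\beta_i\wedge*\beta_j\;X_iX_jP_1^k
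\]
has integral zero on $C_0$, by \eqref{casimir} and orthonormality. The Green operator gives a smooth solution $g_k$ of weight $(0,k)$, independent of $\epsilon$. Put $u_k=P_1^k+\epsilon^2g_k$. Since $d*\beta_i=0$, we obtain
\begin{equation}\label{uk}
\frac{\Delta u_k}{u_k}=\epsilon^2k(k-7)\mu+O(\epsilon^3),\qquad
\nabla\log u_k=\epsilon k\sum x_i\beta_i+O(\epsilon^2).
\end{equation}

\smallskip
\noindent\emph{Step 4. The densities.} Let $(j,k)$ be one of the three weights in (c). For a smooth function $\chi$ on $C_0$, independent of $q$, consider on $C$ the density $f=(1+\epsilon^2\chi)P_0^ju_k$. By \eqref{sigma}, \eqref{P0} and \eqref{uk}, outside the ramification points of $C\to C_0$,
\[
\epsilon^{-2}\,\frac{\Delta f}{f}=\kappa\mu+\Delta\chi+E+o(1),\qquad
\kappa=\frac{j(j-1)}{200}+k(k-7).
\]
The term $E$ comes from $2j\nabla\log P_0\wedge*\nabla\log u_k$, and
\[
|E|\leq\frac{2jk}{\sqrt{200}}\sqrt{\mu\mu'}\leq31\sqrt{\mu\mu'} .
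\]
For the three weights, $\kappa$ equals $0.3$, $-0.39$ and $-5.7$. By \eqref{small}, the continuous form $|\kappa|\mu-31\sqrt{\mu\mu'}$ has positive integral on $C_0$. So we can choose $\chi$ such that
\[
|\kappa|\mu-31\sqrt{\mu\mu'}+\operatorname{sign}(\kappa)\,\Delta\chi>0\quad\text{on } C_0 .
\]
For $q$ large, $\Delta f$ has the sign of $\kappa$ outside finitely many fibers. The observation at the beginning of the proof gives (c).
\end{proof}

\section{Embedding in $\P^n$}

We write $P(E)$ for the bundle of lines in a vector bundle $E$. Let $S\subset P(\Vc_0)\times_CP(\Vc_1)$ be the set of pairs of isotropic lines. It is a projective manifold of dimension $9$ which contains $M$. Let $L_i$ be the bundle $\Oc(1)$ of $P(\Vc_i)$. Two distinct isotropic lines in $\C^3$ are never orthogonal. So the pairing $A\otimes L_0^{-1}\to\Oc$ does not vanish on $M$, and
\begin{equation}\label{AL}
L_0\simeq A\quad\text{in a neighborhood of $M$ in $S$.}
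\end{equation}

In flat trivializations we use stereographic coordinates $\zeta=(\zeta_0,\zeta_1)\in\C\times\C^7$, given by
\[
\xi_i=(1+\zeta_i\cdot\zeta_i,\ 2\zeta_i,\ 1-\zeta_i\cdot\zeta_i).
\]
Then $M=\{\Im\zeta=0\}$, and $\zeta$ is constant on the leaves. The vector $\xi_i$ is a holomorphic frame of $L_i^{-1}$. We call the induced frames of $L_0^jL_1^k$ \emph{flat frames}. On $M$, two of them differ by a positive factor which is locally constant along the leaves. A density of weight $(j,k)$ is a section of $L_0^{-j}L_1^{-k}$ over $M$ which is real in flat frames.

A vector bundle on a curve will be called \emph{positive} if it has a Hermitian metric of positive Griffiths curvature. For a bundle defined near $M$, we only require this along the leaves of $M$. In both cases an extension of positive bundles is positive. Indeed, multiplying the extension form by a small constant gives an isomorphic bundle, whose curvature is close to that of the direct sum. In particular, by the Narasimhan--Seshadri theorem \cite{NS}, a semistable bundle of positive degree on a curve is positive. Normal bundles are denoted by $\nu$.

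\begin{proposition}\label{emb}
After replacing $C$ by a cover, there is an embedding $S\subset\P^l$ such that:
\begin{itemize}
\item[(a)] $\Oc(1)\simeq L_0^6L_1$ in a neighborhood of $M$ in $S$;
\item[(b)] for every linear inclusion $\P^l\subset\P^n$, the bundle $\nu^*_{S/\P^n}\otimes\Oc(3)$ is positive.
\end{itemize}
\end{proposition}

The degree of $A$ is small compared with the genus, so vanishing theorems do not apply. We use two lemmas instead. The first is close to a theorem of Campana and Flenner \cite{CF}, and uses the covering trick of Bloch and Gieseker \cite{BG}.

\begin{lemma}\label{gg}
Let $E$ be a vector bundle of rank $r$ on a curve $C$, and let $\mu_{\max}$ be the largest slope of its subbundles. If $\deg E>(r-1)\mu_{\max}$, then $E$ is globally generated on some cover of $C$.
\end{lemma}

\begin{proof}
Suppose $r=1$. Some power $E^j$ is the pull-back of $\Oc(1)$ by a map to $\P^1$. After the base change by $[x:y]\mapsto[x^j:y^j]$, we have $E^j\simeq B^j$ with $B$ globally generated. The torsion bundle $E\otimes B^{-1}$ is trivial on an \'etale cover.

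Suppose $r\geq2$. On $P(E)$, let $\xi$ be the class of $\Oc(1)$ and $f$ the class of a fiber. For rational $t>\mu_{\max}$ the class $\xi+tf$ is ample \cite{Ha}. We choose $t$ so that
\[
-\xi\cdot(\xi+tf)^{r-1}=\deg E-(r-1)t>0 .
\]
Let $x\in C$ and let $\ell$ be a line in $E_x$. Through $\ell$ there passes a smooth curve which is a complete intersection of divisors in a multiple of $\xi+tf$. It covers $C$, and the subbundle $\Oc(-1)\subset E$ has positive degree on it. By the case $r=1$, on some Galois cover of $C$ the line $\ell$ is spanned by a global section of $E$ at one point above $x$, hence at all of them. Using $r$ independent lines, we get a cover on which $E$ is generated above $x$. It is then generated outside the preimage of a finite subset of $C$. We repeat the argument at each point of this subset.
\end{proof}

\begin{lemma}\label{curve}
Let $A$ be a globally generated line bundle of positive degree on a curve $C$ of genus $g\geq2$. There are an \'etale cover $C''\to C$ and an embedding $C''\subset\P^c$ such that $\Oc(1)\simeq A$ and $\nu^*_{C''/\P^c}\otimes A^3$ is positive.
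\end{lemma}

\begin{proof}
Embed $C$ in its Jacobian $J$. The conormal bundle is the kernel of $H^0(K_C)\otimes\Oc\to K_C$. It has slope $-2$, and it is semistable by Paranjape and Ramanan \cite{PR}. So $\nu^*_{C/J}\otimes A^3$ is positive.

The theta divisor has degree $g$ on $C$, and ${\rm Pic}^0(J)\simeq{\rm Pic}^0(C)$. Hence there is an ample line bundle $B$ on $J$ with $B|_C\simeq A^g$. Let $\pi:J\to J$ be the multiplication by $2g$. Since ${\rm Pic}^0(J)$ is divisible, $\pi^*B\simeq G^g$ with $G$ numerically equivalent to $B^{4g}$. Thus $G$ is the fourth power of an ample bundle. By Mumford \cite{M}, a basis $(s_i)$ of its sections embeds $J$ in a projective space $\P^{c-2}$ as a scheme-theoretic intersection of quadrics. So $\nu^*_{J/\P^{c-2}}\otimes G^2$ is globally generated.

The preimage $C'=\pi^{-1}(C)$ is \'etale over $C$. It is connected because $\pi_1(C)\to\pi_1(J)$ is onto. On $C'$ the bundle $A\otimes G^{-1}$ has finite order. Let $C''\to C'$ be the associated cyclic \'etale cover. It carries an isomorphism $\tau:G\to A$, which the deck transformations multiply by distinct roots of unity. Let $a_0,a_1$ be sections of $A$ on $C$ with no common zero.

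The sections $\tau s_i$, $a_0$, $a_1$ define a map $C''\to\P^c$. Its projection to $\P^{c-2}$ is the \'etale map onto $C'$, and the quotients $a_j/(\tau s_i)$ separate the sheets. So it is an embedding. Its conormal bundle has a filtration with quotients
\[
\nu^*_{J/\P^{c-2}},\qquad \pi^*\nu^*_{C/J},\qquad A^{-1}\oplus A^{-1}.
\]
Each of them is positive after tensoring with $A^3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{emb}]
The quotients of the filtration $A\subset A^\perp\subset\Vc_0$ have degrees $\deg A$, $0$, $-\deg A$. So $\Vc_0\otimes A^3$ has degree $9\deg A$ and $\mu_{\max}=4\deg A$. The bundle $\Vc_1\otimes A$ is semistable of positive degree. By Lemma \ref{gg} we can assume that these two bundles and $A$ are globally generated. By Lemma \ref{curve} we can also assume that $C\subset\P^c$, with $\Oc(1)=A$ and $\nu^*_{C/\P^c}\otimes A^3$ positive.

The $\Vc_i$ are self-dual. Hence $\Vc_0\otimes A^{-3}$ and $\Vc_1\otimes A^{-1}$ are subbundles of trivial bundles. The quotients $R_0$, $R_1$ are globally generated, and both have determinant $A^9$. So $R_i^*\otimes A^9$, which is an exterior power of $R_i$, is globally generated. We obtain embeddings $P(\Vc_i)\subset C\times\P^{c_i}$, with hyperplane bundles $H_0=L_0A^3$, $H_1=L_1A$ and normal bundles $R_i\otimes H_i$. Using the Segre embedding, we get
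\[
S\subset P(\Vc_0)\times_CP(\Vc_1)\subset C\times\P^{c_0}\times\P^{c_1}
\subset\P^c\times\P^{c_0}\times\P^{c_1}\subset\P^l\subset\P^n .
\]
By \eqref{AL}, near $M$ we have $\Oc(1)=AH_0H_1\simeq H_1A^5\simeq L_0^6L_1$. This is (a).

These inclusions give a filtration of $\nu^*_{S/\P^n}$. Near $M$, each quotient becomes globally generated or positive after the twist indicated:
\[
\begin{array}{c|ccccccc}
\text{quotient}&L_0^{-2}&L_1^{-2}&R_0^*H_0^{-1}&R_1^*H_1^{-1}&\nu^*_{C/\P^c}&\nu^*_{\rm Segre}&\Oc(-1)\\ \hline
\text{twist}&A^2&H_1^2A^{-2}&A^{13}&H_1A^9&A^3&H_1^2A^{10}&H_1A^5
\end{array}
\]
Here we used that the Segre variety is cut out by quadrics. The quotient of $\Oc(3)\simeq H_1^3A^{15}$ by each twist has the form $H_1^iA^j$ with $i,j\geq1$. It is positive along the leaves, and (b) follows.
\end{proof}

\section{Constructing pseudoconvex domains}

Put $n_0=2l+1$ and let $n\geq n_0$. We take $S\subset\P^l=\{x_{l+1}=\dots=x_n=0\}$. The section
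\[
\Pi=\sum_{i=0}^l x_i^5\,x_{l+1+i}
\]
of $\Oc(6)$ vanishes on $S$, and its differential does not vanish there. Near $M$ in $S$ we have $\Oc(6)\simeq L_0^{36}L_1^6$. So $h$ is a section of $\Oc(-6)$ over $M$.

We cover $M$ by finitely many holomorphic charts $(z,\zeta,v,w)$ of $\P^n$, each relatively compact in a larger one, with the following properties. We have $S=\{v=0,\,w=0\}$, and $(z,\zeta)$ restrict to the coordinates of Section 3. Moreover $\Pi=we$, where $e$ is a holomorphic frame of $\Oc(6)$ which restricts to a flat frame on $S$. Write $\eta=\Im\zeta=(\eta_0,\eta_1)$, and let $y=(y_i)$ be the real components of $(\eta,v,w)$. Then $M=\{y=0\}$.

Let $F$ be a real function which vanishes to second order on $M$, and let $\sum a_{ij}(z,\Re\zeta)y_iy_j$ be its quadratic part. We denote by $\Hc F$ the complex Hessian of this quadratic part in the variables $(z,\zeta,v)$, where $w$ and the argument $\Re\zeta$ of the $a_{ij}$ are treated as parameters. We evaluate it on a vector $X=(X_z,X_\zeta,X_v,X_w)$. Define
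\[
N_1^2=|\eta|^2|X_z|^2+|X_\zeta|^2,\qquad N_2^2=|v|^2|X_z|^2+|X_v|^2,\qquad N_3^2=|w|^2|X_z|^2,
\]
and $N^2=N_1^2+N_2^2+N_3^2$. Number the groups of variables $\eta,v,w$ by $1,2,3$. A monomial whose two factors lie in the groups $i$ and $j$ contributes $O(N_iN_j)$ to $\Hc F$. In particular $\Hc F=O(N^2)$.

\begin{lemma}\label{levi}
Let $r=-2\Re w+F$, where $F=\sum a_{ij}y_iy_j$ has smooth coefficients. Assume $\Hc F\geq cN^2$ with $c>0$. Then, for $|y|<\delta$, the Levi form of $r$ on $\ker\partial r$ is at least $cN^2/2$. The number $\delta>0$ depends only on $c$ and on the $\Cc^3$ norms of the $a_{ij}$.
\end{lemma}

\begin{proof}
We have $r_z=O(|y|^2)$, $r_\zeta,r_v=O(|y|)$ and $r_w=-1+O(|y|)$. So $\partial r(X)=0$ gives $X_w=O(|y|N)$. Since $r_{z\overline w}=O(|y|)$, the terms of the Levi form which contain $X_w$ are $O(|y|N^2)$. The other entries of the Hessian differ from those of $\Hc F$ by $O(|y|^3)$, $O(|y|^2)$ or $O(|y|)$, according as two, one or none of the derivatives are in the variable $z$. Hence the Levi form is $\Hc F+O(|y|N^2)$.
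\end{proof}

Extend $h$ to a smooth non-vanishing section $\tilde h$ of $\Oc(-6)$ near $M$, and consider the function $W=\tilde h\Pi$. In a chart $W=\tilde hw$, where the function $\tilde h$ is complex-valued and positive on $M$. Since $W$ is a submersion which vanishes on $M$, we can identify a neighborhood of $M$ with a neighborhood of the zero section of the real normal bundle $\nu_M$, so that $W$ is linear on the fibers.

\begin{lemma}\label{Q}
There is a positive definite quadratic form $Q$ on $\nu_M$ such that, in each chart, $\Hc(Q/|\tilde h|)\geq cN^2$ with $c>0$.
\end{lemma}

\begin{proof}
We define three semi-positive forms. On $TS/TM$, let
\[
Q_1=h\,\big(|\eta_0|^2/b_0+|\eta_1|^2/b_1\big).
\]
If a change of chart multiplies $\xi_i$ by $\lambda$, it multiplies $|\eta_i|^2$ by $\lambda^2$ and $h/b_i$ by $\lambda^{-2}$. So $Q_1$ is well defined. We extend it using a smooth projection $\nu_M\to TS/TM$. For one real component $\eta$ and $b=b_i$, a direct computation gives
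\[
\Hc\Big(\frac{\eta^2}{b}\Big)=\frac2b\,\Big|\partial\eta(X)-\frac{\eta\, b_z}{b}X_z\Big|^2-\frac{b_{z\overline z}}{b^2}\,\eta^2|X_z|^2 .
\]
As $b_{z\overline z}<0$, there are constants $c,K>0$ such that
\[
\Hc(Q_1/h)\geq cN_1^2-K(N_2+N_3)N .
\]

By Proposition \ref{emb}, the bundle $\nu_{S/\P^n}\otimes\Oc(-3)$ has a metric of negative Griffiths curvature along the leaves. For $u\in\nu_{S/\P^n}$ put $Q_2(u)=h\,|u\otimes e^{-1/2}|^2$. This does not depend on the flat frame $e$. We pull it back to $\nu_M$. The holomorphic subbundle $\{dw=0\}$, with fiber coordinates $v$, is also negatively curved. Therefore
\[
\Hc(Q_2/h)\geq cN_2^2-K(N_2+N_3)N_3 .
\]

Finally let $Q_3=|W|^2$. The quadratic part of $Q_3/h$ is $h|w|^2$, and $h_{z\overline z}>0$. So $\Hc(Q_3/h)\geq cN_3^2$. It suffices to take $Q=Q_1+\lambda_2Q_2+\lambda_3Q_3$ with $1\ll\lambda_2\ll\lambda_3$.
\end{proof}

Define
\[
\rho=-2\Re W+Q,\qquad \Ec=\{\rho<0\}.
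\]
In a chart, $\rho/|\tilde h|=-2\Re w+F_0+Q/|\tilde h|$, where $F_0=2\Re\big((1-\tilde h/|\tilde h|)w\big)$ vanishes to second order on $M$. We multiply $Q$ by a large constant. Then Lemma \ref{levi} applies to $\rho/|\tilde h|$, and $\Ec$ is a bundle of ellipsoids, relatively compact in the tubular neighborhood. Its boundary is smooth and contains $M$. Near $M$ it is pseudoconvex, and strictly pseudoconvex outside $M$.

We have no control on the rest of $\partial\Ec$, so we cut it off. Fix $s<1$, so close to $1$ that $(h^s)_{z\overline z}>0$ in all the charts. On $\overline\Ec\setminus M$ we have $\Re W>0$, and we can define
\[
\Psi=-\log\Re(W^{-s})+\lambda Q .
\]

\begin{lemma}\label{cap}
For $\lambda$ large, the level sets of $\Psi$ are strictly pseudoconvex at all the points of $\overline\Ec\setminus M$ close enough to $M$.
\end{lemma}

\begin{proof}
Near such a point $x$, we replace the coordinate $w$ by $\tau=w/|w(x)|$. Up to an additive constant, $\Psi=-\log\Re\big((\tilde h\tau)^{-s}\big)+\lambda Q$, where $\tilde h$ and $Q$ are evaluated at $(z,\zeta,v,|w(x)|\tau)$. When $x$ tends to $M$, the $2$-jets of these functions at $x$ accumulate only at $2$-jets of
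\[
\Psi_0+\lambda Q|_{w=0},\qquad \Psi_0=-\log\Re\big((\tau\,\tilde h|_{w=0})^{-s}\big),
\]
at points of the compact set $\{\eta=0,\ v=0,\ |\tau|=1,\ \Re\tau\geq0\}$. So it is enough to treat these jets.

At such a point $\partial_\tau\Psi_0\neq0$ and the differential of $Q|_{w=0}$ vanishes. The complex Hessian of $Q|_{w=0}$ is semi-positive, with kernel $\{X_\zeta=0,X_v=0\}$. In the remaining variables $(z,\tau)$, the sublevel sets of $\Psi_0$ are $\{h^s-a\Re(\tau^{-s})<0\}$, with $a>0$. Their Levi form is $(h^s)_{z\overline z}|X_z|^2$, and $X_z\neq0$ for a non-zero complex tangent vector. Thus, on $\ker\partial\Psi_0$, the Hessian of $\Psi_0$ is positive wherever that of $Q|_{w=0}$ vanishes. The lemma follows by compactness.
\end{proof}

\begin{proposition}\label{U1}
There is a pseudoconvex domain $U_1\subset\P^n$ with smooth boundary which is isotopic to $\Ec$, coincides with $\Ec$ near $M$, and is strictly pseudoconvex outside $M$.
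\end{proposition}

\begin{proof}
On $\overline\Ec\setminus M$, the function $\Psi-s\log|W|$ is bounded and $Q\leq2|W|$. So for $K$ large, the set $\Ec\cap\{\Psi<-K\}$ lies in a neighborhood of $M$ where Lemmas \ref{levi} and \ref{cap} apply. It coincides with $\Ec$ near $M$.

Let $Z$ be the radial vector field of $\nu_M$. We have $Z\rho=Q>0$ on $\partial\Ec\setminus M$, and $Z\Psi=s+2\lambda Q>0$. The corner $\{\rho=0,\Psi=-K\}$ is compact and disjoint from $M$. Near it, $e^{a\rho}-1$ and $e^{a(\Psi+K)}-1$ are strictly psh for $a$ large. We round the corner with their regularized maximum, which is strictly psh and has positive derivative along $Z$. This defines $U_1$. The field $Z$ is outward transverse to $\partial U_1\setminus M$ and to $\partial\Ec\setminus M$. Moving along the rays gives an isotopy from $\Ec$ to $U_1$, equal to the identity near $M$.
\end{proof}

\section{Topology of the domains and the $\dbar$-equation}

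We use Eliashberg's construction of pseudoconvex handles \cite{E}, see also \cite[Chapters 7 and 8]{CE} and \cite[Lemma 3.1]{FS}.

\begin{known}[Eliashberg]
Let $\Omega$ be a smoothly bounded, relatively compact open set in a complex manifold of dimension $n\geq3$. Let $\Lambda$ be an embedded closed disc of real dimension $k\leq n$, attached transversally to $\Omega$ from the outside. Assume that $\partial\Omega$ is strictly pseudoconvex along $\partial\Lambda$. Then $\Omega$ can be modified in an arbitrarily small neighborhood of $\Lambda$ so that the new open set is smooth, is strictly pseudoconvex in that neighborhood, and is isotopic to the union of $\Omega$ and a handle with core $\Lambda$.
\end{known}

The theorem is usually stated for $\Omega$ strictly pseudoconvex everywhere. Its two steps, a $\Cc^0$-small isotopy to a totally real disc with complex tangential boundary and the thickening of that disc, take place near $\Lambda$.

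\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1. The isotopy class.} Note that $n\geq 19$, because $l\geq\dim S=9$. By Proposition \ref{emb}(a), the bundle $\Oc(1)|_M$ has positive transition functions, so it is topologically trivial. Hence the inclusion $M\to\P^n$ is null-homotopic. The set $\overline\Ec$ is a tubular neighborhood of the manifold of centers of the ellipsoids. So $\overline{U_1}$ is a tubular neighborhood of a null-homotopic submanifold $M'$ of dimension $10$. Since $2n\geq22$, homotopic embeddings of $M'$ are isotopic. Therefore $\overline{U_1}$ lies in the interior of a smoothly embedded closed ball $B$.

The cobordism $Y=B\setminus U_1$ is homotopy equivalent to $B\setminus M'$, which is $(n-1)$-connected by general position. So the pair $(Y,\partial B)$ is $(n-1)$-connected. By Wall \cite{W}, a cobordism which is $k$-connected relative to one end, with $k\leq\dim Y-4$, is built on that end without handles of index $\leq k$. Turning this decomposition upside down, we see that $B$ is obtained from $\overline{U_1}$ by attaching handles of index at most $n$.

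By Takeuchi \cite{T}, the function $-\log{\rm dist}(\cdot,\partial D)$ is strictly psh on $D$. It is smooth and has no critical point near $\partial D$. After smoothing it in the interior, Morse theory shows that $\overline D$ is obtained from a ball by attaching handles of index at most $n$. Moving $D$ by an isotopy, we can assume that this ball is $B$.

So $\overline D$ is obtained from $\overline{U_1}$ by attaching handles of index at most $n$. We attach them one at a time, using Eliashberg's theorem; a handle of index $0$ is a small round ball. Each attaching sphere has dimension at most $n-1$, in a boundary of dimension $2n-1$, so we can first move it off $M$. We obtain a smooth domain isotopic to $D$, equal to $\Ec$ near $M$, and strictly pseudoconvex outside $M$. Let $r$ be a smooth defining function for it on $\P^n$, with $r=\rho$ near $M$.

\smallskip
\emph{Step 2. Real-analytic boundary.} Let $\mathcal J$ be the sheaf of ideals of real-analytic functions which is trivial outside $M$ and is generated in each chart by $\Re w$ and the products $y_iy_j$. It is well defined, because a change of chart multiplies $w$ by a holomorphic function which is positive on $M$. It is coherent. By Cartan's Theorem A in the real-analytic category \cite{Ca}, it is generated by finitely many global functions $g_i$ on $\P^n$. Using Taylor's formula and a partition of unity, we write $r=\sum c_ig_i$ with $c_i$ smooth.

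Let $r'=\sum c_i'g_i$, where $c_i'$ is real-analytic and $\Cc^3$-close to $c_i$. Then $U=\{r'<0\}$ has real-analytic boundary, is isotopic to $D$, and $M\subset\partial U$. In each chart, the quotient of $r'$ by a positive function has the form considered in Lemma \ref{levi}, with coefficients $\Cc^3$-close to those of $\rho/|\tilde h|$. So in a neighborhood of $M$ which does not depend on the approximation, $\partial U$ is pseudoconvex, and strictly pseudoconvex outside $M$. On the rest of the boundary, strict pseudoconvexity is an open condition. Since the leaves of $M$ are complex curves in $\partial U$, we get (1) and (2).

A strictly psh function near $\partial U$ would attain its maximum over $M$ at some point. Its restriction to the leaf through that point would be strictly subharmonic, with a local maximum. This proves (3).
\end{proof}

For the $\dbar$-equation we need a stronger form of (3). Let $\omega$ be the Fubini--Study form.

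\begin{proposition}\label{bdd}
On the domain $U$ constructed above, there is no bounded smooth function $u$ with $i\ddbar u\geq\omega$.
\end{proposition}

\begin{proof}
Consider the cones $\Gamma_\kappa=\{{\rm dist}(\cdot,M)<\kappa\Re W\}$. Near $M$, each of them is contained in $U$. Suppose that $u$ exists, and define the real number
\[
m=\sup_\kappa\ \limsup_{x\to M,\ x\in\Gamma_\kappa}u(x).
\]
Given $\epsilon>0$, choose $\kappa$ and points $x_j\in\Gamma_\kappa$ converging to a point of $M$, with $u(x_j)>m-\epsilon$. In one of the charts, consider the discs centered at $x_j$ on which only $z$ varies. We can give them a radius which depends only on the covering by charts. On each disc $y$ is constant, and $\Re W=h\Re w+O(|y|^2)$. So for $j$ large the discs lie in a fixed cone $\Gamma_{\kappa'}$, and they tend to $M$. Since $i\ddbar u\geq\omega$, the maximum of $u$ on the $j$-th disc is at least $u(x_j)+c$, where $c>0$ depends only on the charts. Hence $m\geq m-\epsilon+c$, which is false for $\epsilon<c$.
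\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} to a ball $D$. We choose $\beta$ as in \cite[Theorem 6.1]{S}. Near $\overline U$ we have $\omega=d\varphi$ with $\varphi$ real, and $\beta=\varphi^{0,1}$ is $\dbar$-closed. A solution of $\dbar u=\beta$ is smooth in $U$ and satisfies $i\ddbar(2\Im u)=\omega$. By Proposition \ref{bdd} it is unbounded. The last assertion follows from the Sobolev embedding theorem.
\end{proof}

\section{Currents on a pseudoconvex boundary}

In this section $U\subsetneq\P^n$, $n\geq2$, is any pseudoconvex domain with smooth boundary. Let $r$ be the signed distance to $\partial U$, negative in $U$. Takeuchi's inequality \cite{T} states that $i\ddbar(-\log(-r))\geq c\,\omega$ in $U$, with $c>0$. For $x\in\partial U$, let $\Nc_x$ be the kernel of the Levi form in the complex tangent space.

Choose a $(1,0)$ vector field $\xi$ near $\partial U$ with $\partial r(\xi)=1$. Define $\psi=\sum\xi^j\,\dbar r_j$, where $r_j=\partial r/\partial z_j$. This is a global $(0,1)$-form, a version of the D'Angelo form. In the next lemma, the vanishing of $\dbar\psi$ and the reality of $i\partial\psi$ amount to a lemma of Boas and Straube \cite{BS}. We need one more derivative.

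\begin{lemma}\label{null}
The restrictions of $\dbar\psi$ and $\ddbar\psi$ to $\Nc_x$ vanish. The restriction of $\Theta=-i\partial\psi$ to $\Nc_x$ is real and satisfies $\Theta\geq c\,\omega$.
\end{lemma}

\begin{proof}
Choose coordinates $(z',z_n)$ centered at $x$ in which $r=e^f\varrho$, where
\[
\varrho=2\Re z_n+F(z',\Im z_n),\qquad F=\sum_{j<n}\lambda_j|z_j|^2+\lambda(\Im z_n)^2+O(3).
\]
Let $X\in\Nc_x$ be a constant vector. Add to it a multiple of $\partial/\partial z_n$ to get a complex tangent field. The Levi form of this field is $F_{X\overline X}+O(2)$. It is non-negative and vanishes at $x$, so $dF_{X\overline X}(0)=0$. By polarization, $dF_{X\overline Y}(0)=0$ for $X,Y\in\Nc_x$. Hence $\partial\varrho_j$, $\dbar\varrho_j$ and $\ddbar\varrho_j$ vanish on $\Nc_x$, for all $j\leq n$.

The restrictions to $\Nc_x$ of $\partial u$, $\dbar u$ and $\ddbar u$ depend only on the values of the function $u$ on $\partial U$. Put $G_j=r_j/r_n$. On $\partial U$ we have $G_j=\varrho_j/\varrho_n$ and $\log r_n=f+\log\varrho_n$. So, on $\Nc_x$,
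\[
\dbar G_j=0,\qquad\ddbar G_j=0,\qquad\ddbar\log r_n=\ddbar f .
\]
Now $\psi=\dbar\log r_n+\sum_{j<n}r_n\xi^j\,\dbar G_j$. It follows that $\dbar\psi=0$, $\ddbar\psi=0$ and $\Theta=-i\ddbar f$ on $\Nc_x$.

At the points $(0,-\epsilon)\in U$, the complex Hessian of $-\log(-\varrho)$ vanishes on the vectors of $\Nc_x$. We apply Takeuchi's inequality there and let $\epsilon\to0$. This gives $-i\ddbar f\geq c\,\omega$ on $\Nc_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
(1) By \cite[Proposition 3.1]{S}, the current $T_1=T\wedge\omega^{p-1}$ satisfies $T_1\wedge\partial r=0$ and $T_1\wedge\ddbar r=0$. Since $T$ is positive and the Levi form is semi-positive, $T$ is directed by $\Nc_x$ at almost every point $x$ for its mass measure. So $T$ acts on a form only through its restrictions to the spaces $\Nc_x$.

If $T$ is closed, Lemma \ref{null} gives
\[
0=\langle T,\Theta\wedge\omega^{p-1}\rangle\geq c\,\langle T,\omega^p\rangle ,
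\]
and $T=0$. Suppose now $p\geq2$. By Lemma \ref{null}, on $\Nc_x$ we have
\[
\ddbar(\overline\psi\wedge\psi)=\overline{\partial\psi}\wedge\partial\psi=\Theta^2 .
\]
Since $T$ is $\ddbar$-closed,
\[
0=\langle T,\ddbar(\overline\psi\wedge\psi)\wedge\omega^{p-2}\rangle\geq c^2\langle T,\omega^p\rangle ,
\]
and again $T=0$.

(2) Suppose there is no strictly psh function near $\partial U$. By \cite[Proposition 3.1 and Corollary 3.3]{S}, the boundary carries a non-zero positive $\ddbar$-closed current $T$ of bidimension $(1,1)$ with connected support. As above, its support lies in $\{x:\Nc_x\neq0\}$, so it has finite $2$-dimensional measure. By Dinh and Lawrence \cite{DL}, such a current on a compact manifold is a combination of currents of integration on complex curves. So $T$ is closed, which contradicts (1).
\end{proof}

\begin{question}
What is the least $n$ for which $\P^n$ contains a smoothly bounded pseudoconvex domain with no strictly psh function near its boundary?
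\end{question}

Our construction uses covers of large degree and gives no information for small $n$. A proof that the answer is not $2$ would exclude smooth Levi-flat hypersurfaces in $\P^2$; see \cite{Sha} for that problem.

\end{document}
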